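\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathsf B}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\dv}{\operatorname{div}}
\title{A phase transition for three-dimensional hard spheres\\ in an arbitrarily weak field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Hard spheres in three dimensions are believed to freeze at high fugacity, but it is not known whether the model ever has more than one Gibbs measure. We prove that it does after an arbitrarily weak perturbation. For every $\eta>0$ and every sufficiently large fugacity, we construct a smooth periodic external potential, of size $O(\eta)$ in every $C^k$ norm, in which two crystalline Gibbs measures coexist. They break a reflection symmetry of the potential, and the pressure has a first-order singularity.

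The proof starts from the local inequality behind the Kepler conjecture and has to cope with the infinitely many densest packings. We do not know which of them has the most entropy, and we use log-concavity to find one that is nearly best. Twin planes change the orientation of a crystal without any loss of density. We nevertheless obtain a lower bound on the cost of grain boundaries, from conserved currents built out of spherical harmonics of degrees five and seven. An entropy argument that recombines independent samples then takes the place of the Peierls map.
\end{abstract}

\section{Introduction}
The hard-sphere model is the simplest description of matter that is expected to have both a fluid and a solid phase. Its particles are congruent balls whose only interaction is that they cannot overlap.

We work in $\R^3$ with balls of diameter $1$. A \emph{packing} is a set of points at mutual distances at least $1$. For a fugacity $\lambda>0$, a bounded external potential $V\colon\R^3\to\R$ and a bounded region $A$, the grand-canonical partition function is
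\[
\sum_{k\ge0}\frac{\lambda^k}{k!}\int_{A^k}e^{-\sum_iV(x_i)}\prod_{i<j}\mathbf 1\{|x_i-x_j|\ge1\}\,dx .
\]
Its summands define a distribution on packings in $A$. A \emph{Gibbs measure} is a law on packings of $\R^3$ whose conditional law in each bounded region is this distribution, restricted to packings compatible with the outside. A \emph{phase transition} occurs if there is more than one Gibbs measure.

Much is known about the fluid. Michelen and Perkins~\cite{MP} proved uniqueness for $\frac{4\pi}3\lambda<e$, and Friedrich, G\"obel, Krejca and Pappik~\cite{FGKP} gave an efficient approximation algorithm in that range. G\"obel et al.~\cite{GJMPPS} extended both results to $\frac{4\pi}3\lambda<11.6$, with spatial mixing for every $V\ge0$. These works concern all dimensions, and they ask how far uniqueness and efficient algorithms extend.

Freezing has been seen in simulations since 1957~\cite{AW}, but no proof is known in $\R^3$. Phase transitions have been proved for hard disks in the hyperbolic plane~\cite{BMP}, for spheres with centers on $\mathbb Z^3$~\cite{MSS}, for specially shaped tiles~\cite{BLRW}, for two species~\cite{Rue}, for many-body interactions~\cite{LMP,DR}, and for specially constructed long-range pair potentials~\cite{OAI}. Order is also known for disks with a prescribed neighbor graph~\cite{Gaal}. Each of these models differs substantially from hard spheres in $\R^3$. We change only the one-particle weight, and by arbitrarily little. The setting resembles experiments on laser-induced freezing~\cite{CAC}.

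\begin{theorem}\label{thm:main}
There are absolute constants $C_k$ with the following property. For every $\eta\in(0,1)$ there is $\lambda_0$ such that for every $\lambda\ge\lambda_0$ there are
\begin{itemize}
\item a reflection $\Theta$ and two disjoint periodic packings $\Omega_+$ and $\Omega_-=\Theta\Omega_+$, and
\item a smooth periodic potential $V=V\circ\Theta$, with periods bounded in terms of $\eta$, such that $0\le V\le\eta$ and $\|\nabla^kV\|_\infty\le C_k\eta$ for all $k$,
\end{itemize}
for which the following hold.
\begin{enumerate}
\item Hard spheres with fugacity $\lambda$ in the potential $V$ have two distinct periodic Gibbs measures $\mu_+$ and $\mu_-$, exchanged by $\Theta$. Under $\mu_\pm$, the expected fraction of centers farther than $\eta$ from $\Omega_\pm$ is at most $\eta$.
\item There is a smooth periodic $V_1$ such that the pressure in the potential $V-hV_1$ is not differentiable at $h=0$.
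\end{enumerate}
\end{theorem}

The potential is measured in units of the thermal energy. Its strength is thus arbitrarily small compared with the temperature, and not just with the chemical potential $\log\lambda$. It confines no particle, and vacancies, dislocations and grain boundaries are all allowed. To our knowledge, this is the first phase transition for an arbitrarily small perturbation of hard spheres in $\R^3$.

Theorem~\ref{thm:main} does not settle the case $V=0$, because $\lambda_0$ depends on $\eta$. The potential also depends on $\lambda$, as its period has to follow the thermal expansion of the crystal.

The next three subsections describe the proof and its relation to earlier methods.

\subsection{Local energy and the entropy of stackings}
The proof of the Kepler conjecture~\cite{Hal05,FH} writes the number of particles missing from a densest packing as a sum of nonnegative local terms. In the language of~\cite{HS}, this is an $m$-potential, and $\beta\sim\log\lambda$ acts as an inverse temperature. The ground states are the Barlow packings, that is, all stackings of triangular layers.

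Different stackings have different entropies. The differences are known only numerically~\cite{BFMH}, and they may be much larger than $\eta$. A weak field can therefore only select a stacking that is already almost optimal. In Section~\ref{sec:free} we bound the free energy of an arbitrary configuration from above. We match this bound, to any fixed precision, by small vibrations around a periodic \emph{template}. The main tool is Brunn's concavity theorem, which lets us average the gaps between spheres over the symmetries of a stacking.

\subsection{Conserved currents}
Our potential has shallow wells at the sites of two templates of different orientation. We need a boundary between them to cost order $\beta$ per unit area. In the plane, the orientation of a nearly perfect crystal changes continuously along any path without defects. This fails in space. The orientation jumps across twin planes at no cost in density, and repeated twinning can produce a dense set of orientations.

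In Section~\ref{sec:field} we construct vector fields that are divergence-free in every Barlow packing, also across twin planes, and that still distinguish the templates. The starting point is the classical fact that spherical harmonics of degree five sum to zero over a regular tetrahedron (see~\cite{DGS}). We use these fields as Jin and Kohn~\cite{JK} and DeSimone et al.~\cite{DKMO} use entropies for the eikonal equation.

\subsection{Gluing instead of flipping}
A reflection cannot be applied inside a contour without moving the contour, so there is no Peierls map. Nor do we have the expansions of the pure phases that Pirogov--Sinai theory~\cite{Zah} would require. Instead, we show in Section~\ref{sec:glue} that joining two samples of the \emph{same} phase is much cheaper than a grain boundary.

In Section~\ref{sec:coex} we cover space with the pieces of one phase, taken from independent samples, as in Matheron's dead leaves model~\cite{Mat}. By Shearer's inequality~\cite{CGFS}, no free energy is lost in the bulk. Hence a Gibbs distribution with many large contours could be improved, which is impossible. Entropy proofs of order for lattice hard-core models go back to Kahn~\cite{Kahn}; see~\cite{HP} for recent work.

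\subsection{Outlook}
The field does two things. It reduces the possible orientations to two, and it fixes the stacking and the position of each crystal, which is what makes gluing cheap. Removing it would require control of the elastic modes on all scales. It may also require knowing which stacking has the most entropy. The currents of Lemma~\ref{lem:current} do not involve the field and may be useful for that problem.

\section{Preliminaries}\label{sec:prelim}
We write $|A|$ for volume, $\#X$ for cardinality, $B(z,\rho)$ for a ball, $B_M=B(0,M)$, and $A^{+\rho}$ for the $\rho$-neighborhood of $A$. Point sets $X,Y$ are \emph{$s$-close on $A$} if each point of $X\cap A$ is within $s$ of $Y$, and each point of $Y\cap A$ is within $s$ of $X$. By convention, this always holds when $s\ge1/10$.

\subsection{Integrals and entropy}
The integral $\int dY$ over finite subsets of $A$ means $\sum_k\frac1{k!}\int_{A^k}$. For a function $F\ge0$ on packings, define the upper integral
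\[
I_A[F]=\int\sup\{F(X):X\cap A=Y\}\,dY ,
\]
where $\sup\emptyset=0$. For disjoint $A,A'$ we have $I_{A\cup A'}[FF']\le I_A[F]\,I_{A'}[F']$.

For a random packing $X$, let $\mathsf h(X\cap A)$ be the differential entropy with respect to $dY$. It is subadditive in $A$, and Jensen's inequality gives
\begin{equation}\label{eq:var}
\Ex\log F(X)+\mathsf h(X\cap A)\le\log I_A[F].
\end{equation}
Suppose $A$ is cut into finitely many parts. Let $S$ be a random union of parts, independent of $X$, that contains each part with probability exactly $\theta$. Shearer's inequality states that
\begin{equation}\label{eq:shearer}
\Ex_S\,\mathsf h(X\cap S)\ge\theta\,\mathsf h(X\cap A).
\end{equation}
It follows from the chain rule in a fixed order of the parts, since conditioning on fewer parts increases entropy.

\subsection{Barlow packings}
Identify the horizontal plane with $\mathbb C$ and let $\Lambda=\mathbb Z[e^{i\pi/3}]$. An \emph{upright Barlow packing} consists of horizontal translates of $\Lambda$ at vertical spacing $\sqrt{2/3}$. Each layer is shifted from the previous one by $\pm(1+e^{i\pi/3})/3$. A \emph{Barlow packing} is a congruent copy of an upright one.

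Its points are \emph{sites}, and they have density $\sqrt2$. Pairs of sites at distance $1$ are \emph{bonds}. The twelve bond vectors at a site sum to zero. An upright Barlow packing is invariant under $\Lambda$, and under rotation by $2\pi/3$ about the vertical line through any site.

The bonds are the edges of a tiling by regular tetrahedra and octahedra, the \emph{cells}. Each bond lies in two cells of each kind. Both kinds are infinitesimally rigid, so their edge lengths are smooth local coordinates for their shapes. Where a packing $X$ is very close to a Barlow packing on a large ball, it inherits bonds and cells. The \emph{gap} of such a bond is its length minus $1$.

\subsection{The Hales--Ferguson inequality}
A packing is \emph{saturated} if no point can be added to it.

\begin{theorem}[\cite{Hal05,FH}]\label{thm:HF}
There is a measurable, translation-invariant rule that assigns a bounded number $e_Y(y)$ to each point $y$ of a saturated packing $Y$. It depends only on $Y$ within bounded distance of $y$ and has the following properties.
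\begin{enumerate}
\item[(a)] On a flat torus $\T$, we have $\sum_ye_Y(y)=\sqrt2\,|\T|-\#Y$.
\item[(b)] We have $e_Y\ge0$. If $Y_n\to Y$ locally and $e_{Y_n}(0)\to0$, then the point $0$ has twelve neighbors at distance $1$ in $Y$, arranged as in the fcc or the hcp packing.
\item[(c)] If $Y$ is close enough to a Barlow packing on a large enough ball around $y$, then $e_Y(y)$ is a sum of nonnegative shares, one from each cell at $y$. The shares of a cell $K$ add up to
\[
e(K)=\sqrt2\,(|K|-|K_0|)-\gamma\,(\operatorname{sol}K-\operatorname{sol}K_0).
\]
Here $K_0$ is the regular cell, $\operatorname{sol}$ is the sum of the solid angles, and $\gamma$ is a constant.
\end{enumerate}
\end{theorem}

We explain how this is read off from the sources, which use balls of radius $1$. With their score $\sigma$, we take $e=(8\,\mathit{pt}-\sigma)/(4\delta_{\rm oct}\sqrt{32})$. Locality and (a) say that $\sigma$ redistributes the compression $\Gamma$ locally; see~\cite[Proposition~3.14]{FH} and~\cite{Lag}. Part~(b) is the main inequality together with its equality case~\cite[Section~1, in particular Theorem~1.7]{Hal05}, since $\sigma$ is continuous on the compact space of decomposition stars.

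In (c), the standard clusters at $y$ are eight quasi-regular tetrahedra and six quad clusters. Each tetrahedron gives the score $\Gamma(K)\le\mathit{pt}$ to each of its vertices. Each octahedron is either split into four quarters or divided among the $V$-cells of its six vertices. In both cases its six quad clusters score $4\Gamma(K)$ in total~\cite[(3.9)--(3.11)]{FH}, and each scores at most $0$~\cite[Lemma~3.13]{FH}.

We also use that a nonempty packing in which every point has the fcc or hcp arrangement of neighbors is a Barlow packing~\cite[Section~1.3]{Hal12}.

\subsection{Two inequalities from analysis}
Let $P$ be a cube of side $r$. The \emph{Korn--Poincar\'e inequality}~\cite[Chapter~II]{Tem} states that for every Lipschitz $U\colon P\to\R^3$ there is an infinitesimal rigid motion $U_0$ with $\|U-U_0\|_1\le Cr\|\nabla U+\nabla U^{\mathsf T}\|_1$.

\emph{Bogovskii's formula}~\cite[Lemma~III.3.1]{Gal} solves $\dv\psi=u$ for every bounded $u$ of mean zero on $P$. The solution lies in $W_0^{1,q}(P)$, and $\|\nabla\psi\|_q\le C_q\|u\|_q$ for $1<q<\infty$. The kernel of the formula is bounded by $C|x-y|^{-2}$, so also $\|\psi\|_1\le Cr\|u\|_1$ and $\|\psi\|_\infty\le Cr\|u\|_\infty$.

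\section{A local energy}\label{sec:energy}
Fix a grid of congruent rectangular \emph{blocks} with sides at least $10$, and a reflection $\Theta$ in one of its planes. Both are chosen in Section~\ref{sec:field}. The constants in this section do not depend on them. All tori are unions of blocks.

\begin{proposition}\label{prop:energy}
There are constants $R\ge10$ and $s_0>0$, and a measure $E_X\ge0$ for every packing $X$, covariant under $\Theta$ and block translations, such that the following hold.
\begin{enumerate}
\item[(E1)] On a torus, $\#X+E_X(\T)=\sqrt2\,|\T|$.
\item[(E2)] $E_X(A)$ depends only on $X\cap A^{+R}$, and $E_X(B(z,1))\le C$.
\item[(E3)] Suppose that for each $z\in A$, the packing $X$ is $s_0$-close to a Barlow packing on $B(z,R)$. Then
\[
\sum_{K\subset A}e(K)\le E_X(A)\le\sum_{K\cap A\ne\emptyset}e(K).
\]
If the gaps of $K$ sum to $s$, then $e(K)=s/12+O(s^2)$ for a tetrahedron and $e(K)=s/6+O(s^2)$ for an octahedron.
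\item[(E4)] For every $\rho$ there are $\rho'$ and $C_\rho$ such that every $X$ is $C_\rho E_X(B(z,\rho'))$-close to a Barlow packing on $B(z,\rho)$.
\end{enumerate}
\end{proposition}

By (E3), the energy is, to first order, one half of the sum of all gaps.

\begin{proof}
Subdivide the blocks periodically into boxes with sides in $[1,2]$. Color the boxes periodically with eight colors, so that boxes of equal color are at distance at least $1$. Color by color, and in each closed box, repeatedly add the lexicographically first point that fits. This local rule gives a saturated packing $Y\supseteq X$. Put mass $e_Y(y)+\mathbf 1\{y\notin X\}$ at each $y\in Y$. Finally, average this construction with its mirror image under $\Theta$.

Now (E1), (E2) and the first part of (E3) follow from Theorem~\ref{thm:HF}, as no point fits into a nearly perfect Barlow packing. The function $e(K)$ is smooth in the edge lengths. By symmetry, all its partial derivatives at $K_0$ are equal. Under dilation its derivative is $3\sqrt2\,|K_0|$, which is $1/2$ for the tetrahedron and $2$ for the octahedron. This gives the coefficients.

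For (E4), we first claim that there are $\rho'$ and $c>0$ such that $E_X(B(z,\rho'))<c$ forces $X$ to be $s_0$-close to a Barlow packing on $B(z,\rho+R+10)$. Otherwise, take counterexamples with $\rho'\to\infty$ and $c\to0$, and translate $z$ to the origin. No point is added to them in $B(0,\rho')$. By Theorem~\ref{thm:HF}(b), any local limit is a Barlow packing, a contradiction.

In the situation of the claim, (E3) bounds all gaps in $B(z,\rho+5)$ by $CE_X(B(z,\rho'))$. Move the Barlow packing so that one cell fits up to an error of this order. Passing from cell to cell through shared faces gives (E4). If the energy is at least $c$, then (E4) holds by our convention once $C_\rho\ge1/(10c)$.
\end{proof}

Define $\beta$ by $\lambda=\beta^3e^\beta$. Write $V(Y)=\sum_{y\in Y}V(y)$ and
\[
\omega(X;A)=\beta^{3\#(X\cap A)}\exp\bigl(-\beta E_X(A)-V(X\cap A)\bigr).
\]
This weight is multiplicative in $A$. By (E1), the Gibbs distribution on a torus has density $\omega(X;\T)/Z$, where $Z=\int\omega(X;\T)\,dX$ and the integral runs over packings.

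\section{The free energy near close packing}\label{sec:free}
Fix a precision $\eps\in(0,1/2]$. Constants $C,c$ do not depend on $\eps$. Unless stated otherwise, $O(\cdot)$ and $o(\cdot)$ refer to $\beta\to\infty$ and may depend on $\eps$.

\subsection{The linear model}
For a vector field $U$ on the sites of a Barlow packing $\Omega$ and a bond $xy$, put $dU(xy)=(U(y)-U(x))\cdot(y-x)$. If each site $x$ moves to $x+U(x)/\beta$, with $U$ bounded, then the bond has gap $dU/\beta+O(\beta^{-2})$. Since the bond vectors at a site sum to zero, the sum of $dU$ over the bonds of a region is a boundary term.

Fix $M\ge1$ and an integer $m\ge2$, and let $\Omega$ be upright. The \emph{prism} $Q_x$ of a site $x$ lies in the layer of $x$ and the $m-1$ layers above it. It consists of the sites whose horizontal offset from $x$ is in the open Voronoi hexagon of $m\Lambda$. For a function $g\ge0$ on the bonds of $Q_x$, set
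\[
p_x(g)=\Pr\bigl[dw\ge-g\text{ on all bonds of }Q_x\bigr],\qquad w\text{ uniform in }B_M^{Q_x}.
\]
This function is increasing in $g$. By Brunn's theorem it is also log-concave.

For $a,b_0,\dots,b_{m-2}\ge0$, let $g_{a,b}$ equal $a$ on horizontal bonds, and $b_k$ on bonds between layers $k$ and $k+1$ of the prism. Define
\begin{equation}\label{eq:f}
\frac f{\sqrt2}=\log|B_M|+\sup\Bigl\{m^{-3}\log p_x(g_{a,b})-\frac32\Bigl(a+\frac1m\sum_kb_k\Bigr)\Bigr\},
\end{equation}
where the supremum runs over all $\Omega$, $x$, $a$ and $b$. Taking $a=b_k=2$ and requiring $|w|\le1$ shows that $f\ge-9$.

\begin{lemma}\label{lem:avg}
Let $r$ be large in terms of $M,m,\eps$. Let $P$ be a cube of side $r$ in any position, and let $g=dU\ge0$ on the bonds of $\Omega\cap P$. Then
\[
\log\operatorname{vol}\{w\in B_M^{\Omega\cap P}:dw\ge-g\}\le(f+\eps)r^3+\bigl(\tfrac12+\eps\bigr)\textstyle\sum g .
\]
\end{lemma}

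\begin{proof}
Cut $\Omega$ into slabs of $m$ layers. In each slab, take the disjoint prisms based at one coset of $m\Lambda$ in the bottom layer. Drop all constraints outside these prisms and average over the offsets. This bounds the left-hand side by
\begin{equation}\label{eq:prisms}
\#(\Omega\cap P)\log|B_M|+m^{-3}\sum_{Q_x\subset P}\log p_x(g).
\end{equation}

Put $h=r^{2/3}$. Call a site \emph{inner} if it lies at least $2h$ inside $P$. Choose a probability distribution $\phi$ on $\Lambda\cap B_h$ whose first and second differences have $\ell^1$-norms at most $C/h$ and $C/h^2$. Let $\tilde U=\phi*U$ and $\tilde g=\phi*g=d\tilde U$ be the horizontal convolutions. Let $\bar g_x$ be the average of $\tilde g$ over the three rotations about the vertical through $x$. The terms $\log p_x$ are nonpositive, so log-concavity and symmetry give
\begin{equation}\label{eq:jensen}
\sum_{Q_x\subset P}\log p_x(g)\le\sum_{x\text{ inner}}\sum_v\phi(v)\log p_{x+v}(g)\le\sum_{x\text{ inner}}\log p_x(\bar g_x).
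\end{equation}

Next we show that $\tilde g$ varies slowly. Split each octahedron into four tetrahedra and interpolate $U$ affinely. By rigidity, the symmetrized gradient on a cell is at most $C$ times the sum of $g$ over its edges. After subtracting an infinitesimal rigid motion, the Korn--Poincar\'e inequality gives $\sum|U|\le Cr\sum g$. Here the left sum omits the sites within distance $10$ of the surface of $P$.

Write $\tilde g_n(y)$ for the value on the bond from $y$ to $y+n$. Write $D_e$ for the difference along a horizontal bond vector $e$. There are upward bond vectors $n,n'$ at $y$ with $n'-n=e$, and expanding the definitions gives
\begin{equation}\label{eq:compat}
\tilde g_e(y+n)-\tilde g_e(y)=D_e\tilde g_{n'}(y)-D_e\tilde g_n(y)-n'\cdot D_eD_e\tilde U(y+n).
\end{equation}

Let $\Delta_x$ be the largest difference between the values of $\tilde g$ on two parallel bonds within distance $3m$ of $x$ that are either both horizontal or join the same two layers. Two such bonds are linked by a chain of horizontal steps and steps of the form~\eqref{eq:compat}, of length bounded in terms of $m$. Therefore
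\[
\sum_{x\text{ inner}}\Delta_x\le C_m(h^{-1}+rh^{-2})\textstyle\sum g\le2C_mr^{-1/3}\sum g .
\]

Fix one upward bond vector for each layer. Let $x_k$ be the site reached from $x$ by $k$ such steps. The three rotations of a bond have three different directions. Hence $\bar g_x\le g_{a,b}$ for
\[
a=\Delta_x+\frac1{3m}\sum_{k=0}^{m-1}\sum_e\tilde g_e(x_k),\qquad b_k=\Delta_x+\frac13\sum_n\tilde g_n(x_k),
\]
where $e$ runs over the three horizontal directions and $n$ over the three upward ones.

Now bound $\log p_x(g_{a,b})$ by~\eqref{eq:f} and sum over the inner sites. Each map $x\mapsto x_k$ is injective, so the terms $\frac32(a+\frac1m\sum b_k)$ add up to at most $\frac12\sum g+3\sum\Delta_x$. At most $Chr^2$ sites are not inner. With~\eqref{eq:prisms} and~\eqref{eq:jensen}, this proves the lemma for large $r$.
\end{proof}

\subsection{An upper bound for all packings}
A \emph{tile} is a box with sides in $[\sqrt\beta,2\sqrt\beta]$. We first show that little information is needed to locate all particles of a tile up to an error $M/\beta$.

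\begin{lemma}\label{lem:cover}
There is $M=M(\eps)$ such that, for large $\beta$ and every tile $A$, the packings can be divided into classes $\mathcal C$, with numbers $t_{\mathcal C}\ge0$, as follows.
\begin{enumerate}
\item We have $\sum_{\mathcal C}e^{-t_{\mathcal C}}\le e^{\eps|A|}$, and $t_{\mathcal C}\le\eps\beta E_X(A)$ for $X\in\mathcal C$.
\item For $X,X'\in\mathcal C$, there is a bijection $X\cap A\to X'\cap A$ that moves each point by at most $M/\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ and $M_0$ be large constants. Cut $A$ by a grid into boxes $P$ with sides in $[L,2L]$ and centers $z_P$. Apply (E4) with $\rho=10L$. Call $P$ inner if $B(z_P,\rho')\subset A$, where we may assume $\rho'\ge\rho$. We record the particles of $X\cap A$ within distance $1$ of the other boxes to precision $1/\beta$. This has $\beta^{O(\beta)}=e^{o(|A|)}$ outcomes.

For inner $P$, let $n_P$ be the least positive integer such that $X$ is $n_PM_0/\beta$-close to a Barlow packing on $B(z_P,10L)$. By (E4) and bounded overlap, there is $c_L>0$ with
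\[
c_LM_0\sum_P(n_P-1)\le\beta E_X(A).
\]
We record $n_P$ and a \emph{sketch}, which is a set that is $2M_0/\beta$-close to $X$ on $P^{+1}$.

Order the inner boxes so that each one after the first shares a face with an earlier one. The first box needs $\beta^{O(1)}$ options. For a later box, the earlier sketch locates a triangle of bonds up to an error $Cn_PM_0/\beta$. There are at most $2^{CL}$ Barlow patches of radius $CL$ through a given triangle. So the Barlow packing near $P$ is within $CLn_PM_0/\beta$ of one of $2^{CL}$ known patches.

If $n_P=1$, we take the sketch from a net of rigid images of these patches. This needs $L^C2^{CL}\le2^{C'L}$ options. If $n_P>1$, we round every particle, which needs at most $(Ln_P)^{CL^3}$ options. The latter bound is trivial when $n_PM_0/\beta$ is bounded away from zero, so no triangle is needed in that case.

A class consists of the packings with the same record. Set $t_{\mathcal C}=\eps c_LM_0\sum(n_P-1)$ and $M=4M_0$. Each later box contributes to $\sum e^{-t_{\mathcal C}}$ a factor of at most
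\[
2^{C'L}+\sum_{n\ge2}(Ln)^{CL^3}e^{-\eps c_LM_0(n-1)} .
\]
If we choose first $L$ and then $M_0$ large, this is at most $e^{\eps L^3/2}$.
\end{proof}

A class occupies volume at most $(|B_M|/\beta^3)^{\#(X\cap A)}$. So Lemma~\ref{lem:cover} with $\eps=1/2$ gives an absolute constant $C_0$ with
\begin{equation}\label{eq:crude}
I_A\bigl[\beta^{3\#(X\cap A)}e^{-\beta E_X(A)/2}\bigr]\le e^{C_0|A|}.
\end{equation}
Put $K_*=4(C_0+9)$. Call a tile \emph{hot} if $\beta E_X(A)>K_*|A|$. Let $H_X(A)=\beta E_X(A)$ for a hot tile, and $H_X(A)=0$ otherwise. From now on, $M=M(\eps)$ in~\eqref{eq:f}.

\begin{proposition}\label{prop:upper}
For every fixed $m$, all large $\beta$ and every tile $A$,
\[
I_A\bigl[\beta^{3\#(X\cap A)}e^{-\beta E_X(A)+H_X(A)/4}\bigr]\le e^{(f+C\eps)|A|}.
\]
\end{proposition}

\begin{proof}
By~\eqref{eq:crude}, the packings for which $A$ is hot contribute at most $e^{-9|A|}\le e^{f|A|}$. The other packings lie in at most $e^{C\eps|A|}$ classes. Fix one such class and a member $X^0$ for which $A$ is not hot. Describe the members by their displacements $w/\beta$ from $X^0$, where $|w|\le M$. The Jacobian cancels the power of $\beta$.

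Take $r$ large as in Lemma~\ref{lem:avg}. Fill $A$, up to a negligible part, with cubes of side $r+10$. Let $P$ denote the concentric cubes of side $r$, with centers $z_P$. Apply (E4) with $\rho=2r+R$. Call $P$ \emph{tame} if $B(z_P,\rho')\subset A$ and $\beta E_{X^0}(B(z_P,\rho'))\le T$. Choose $r$ and then the constant $T$ large. By Markov's inequality, the particles outside the tame cubes then contribute a factor of at most $e^{\eps|A|}$, and the tame cubes cover all but an $\eps$-fraction of $A$.

Near a tame cube, $X^0=\{x+U(x)/\beta\}$ for a Barlow packing and some $U=O(1)$. Put $g=dU+\eps=d(U+\eps x)$. For large $\beta$, the hard-core constraints imply $g\ge0$ and $dw\ge-g$. Moreover $|\sum_Pdw|\le CMr^2$. By (E3), each member $X$ of the class therefore has $\beta E_X\ge\frac12\sum_Pg-C\eps r^3$ on the cube of side $r+10$.

By Lemma~\ref{lem:avg}, each tame cube contributes a factor of at most $\exp((f+C\eps)r^3+\eps\sum_Pg)$. Finally, (E3) for $X^0$ shows that the sum of $g$ over all tame cubes is at most $C|A|$.
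\end{proof}

\subsection{The template}
Choose a prism $Q$ and values $a,b$ that come within $\eps$ of the supremum in~\eqref{eq:f}. Add one shift to the $m-1$ shifts between the layers of $Q$, and repeat the sequence periodically. This gives an upright Barlow packing that consists of slabs of $m$ layers. We assume that it contains the origin. Extend $g=g_{a,b}$ to it periodically, with $g=0$ between slabs.

The \emph{template} $\Omega_+$ arises by dilating this packing horizontally and moving its layers vertically, so that every bond has length $1+(g+\eps)/\beta$. It is periodic under the dilated lattice $\Lambda$, and vertically with a period of $3m$ layers. In each slab we fix the copies of $Q$ based at one coset of the dilated lattice $m\Lambda$. We make this choice with the same vertical period.

For a set $\Sigma$ of sites, let $\partial\Sigma$ be the set of its sites that have a bond leaving $\Sigma$.

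\begin{lemma}\label{lem:trial}
Let $m$ be large in terms of $\eps$, and let $\beta$ be large. Let $\Sigma\subset\Omega_+$ be finite, and let $D\colon\Sigma\to\R^3$ change by at most $\eps/(2\beta)$ along each bond. Then there is $\mathcal W\subset B_M^\Sigma$ with the following properties.
\begin{enumerate}
\item For $w\in\mathcal W$, the points $x+D(x)+w(x)/\beta$ form a packing, and $|w|\le\eps/10$ within distance $3R$ of $\partial\Sigma$.
\item With the sum running over the cells that have all their vertices in $\Sigma$,
\[
\int_{\mathcal W}e^{-\beta\sum_Ke(K)}\,dw\ge\exp\Bigl(\bigl(f/\sqrt2-C\eps\bigr)\#\Sigma-O(\#\partial\Sigma)\Bigr).
\]
\end{enumerate}
Here we assume $|D|\le1/10$.
\end{lemma}

\begin{proof}
Use the prisms that lie in $\Sigma$ at distance more than $3R$ from $\partial\Sigma$. On such a prism, let $\chi(x)=\min\{1,\eps\,d(x)/(10M)\}$, where $d(x)$ is the graph distance to the sites outside the prism. Put $w=\chi w'$, where $|w'|\le M$ and $dw'\ge-g$. At all other sites, allow any $w$ with $|w|\le\eps/10$.

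Inside a prism, $dw\ge-g-\eps/10$. On all other bonds, $dw\ge-\eps/5$. So every gap is at least $(\eps-\eps/5-\eps/2-o(1))/\beta>0$. Sites without a bond are at distance at least $\sqrt2-o(1)$ and cause no conflict.

Only $C(M/\eps)m^2$ sites per prism have $\chi<1$ or lie between prisms. For large $m$, the volume per prism is thus at least $p_x(g_{a,b})|B_M|^{m^3}e^{-\eps m^3}$. The sum of $dw$ is $O(\#\partial\Sigma)$. By (E3), $\beta\sum e(K)$ is therefore at most $\frac32(a+\frac1m\sum b_k)+C\eps$ per site, up to an error $O(\#\partial\Sigma)$. The claim follows from the choice of $Q$, $a$ and $b$.
\end{proof}

\section{The field and the cost of grain boundaries}\label{sec:field}
From now on, $C$ and $c$ may depend on $\eta$. We choose $t$ small in terms of $\eta$, and then $\beta$ large in terms of $t$. We set
\begin{equation}\label{eq:param}
\delta=t^5,\qquad\tau=t^{12},\qquad\eps=t^{13},\qquad\ell=t^{-11}\beta .
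\end{equation}
Blocks will have sides of about $\ell$. A bad block will cost order $\tau\ell^3$, whereas gluing along a block will cost $Ct^{25/2}\ell^3$.

\subsection{Two templates}
We describe the geometry before the horizontal dilation, and then dilate it along with $\Omega_+$.

All sites project into the lattice $\Lambda'=\Lambda/(i\sqrt3)$. The vectors $v=2+i\sqrt3$ and $v'=i\sqrt3\,v$ are orthogonal and lie in $\Lambda$. Let $\Theta$ be the reflection in a vertical plane given by $z\mapsto(v^2/7)\bar z+sv'$. The horizontal differences between the sites of $\Omega_-=\Theta\Omega_+$ and those of $\Omega_+$ lie in the discrete set $\frac17\Lambda'+sv'$.

Fix a real $s$ such that this set has no vector of length $0$, $1/\sqrt3$ or $1$, and such that the mirror misses $\Lambda'$. Then there is an absolute $\delta_1\in(0,1/100)$ such that no distance between $\Omega_+$ and $\Omega_-$ is within $10\delta_1$ of $0$ or $1$. The horizontal bonds of $\Omega_\pm$ have angles $\vartheta_\pm$ modulo $\pi/3$. Since $(v^2/7)^6\ne1$, we have $e^{6i\vartheta_+}\ne e^{6i\vartheta_-}$.

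Fix a smooth radial function $\varphi\colon\R^3\to[0,1]$, supported in $B_{\delta_1}$, such that $1-\varphi(x)$ is comparable to $\min\{1,|x|^2\}$. Define
\[
V(x)=\eta\Bigl(1-\sum_{y\in\Omega_+\cup\Omega_-}\varphi(x-y)\Bigr).
\]
This potential has the properties listed in Theorem~\ref{thm:main}.

The edges of a block are multiples of $mv$, of $mv'$ and of the vertical period, with lengths $\ell+O(1)$. We place the grid so that the mirror is one of its planes and all its planes keep a fixed distance from the sites. We cut the blocks into tiles, periodically and symmetrically under $\Theta$. For a region $A$, define
\[
\cost(A)=\sum_{\text{tiles }A'\subset A}\bigl(V(X\cap A')+H_X(A')/4\bigr).
\]
For a union of tiles, $E_X(A)\le(4\cost(A)+K_*|A|)/\beta$.

\begin{lemma}\label{lem:match}
For every $\rho$ there are $\rho'$ and $c>0$ such that the following holds for all $0<s\le\delta_1$. If $E_X(B(z,\rho'))<c$ and $V(X\cap B(z,\rho'))<cs^2$, then $X$ is $s$-close to $\Omega_+$ or to $\Omega_-$ on $B(z,\rho)$.
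\end{lemma}

\begin{proof}
By (E4), $X$ is $\delta_1$-close to a Barlow packing on $B(z,\rho+10)$. Every particle there is within $s$ of a site of $\Omega_+\cup\Omega_-$. By the choice of $\delta_1$, bonded particles belong to the same template. Hence all particles near $z$ do. Each has twelve neighbors, so the twelve neighbors of an occupied site are occupied as well.
\end{proof}

\subsection{Conserved currents}
\begin{lemma}\label{lem:current}
There are smooth, translation-invariant maps $J^1,J^2,J^3$ from regular unit tetrahedra and octahedra to $\R^3$ with the following properties.
\begin{enumerate}
\item If $K$ and $K'$ share a face with normal $n$, then $J^k(K)\cdot n=J^k(K')\cdot n$.
\item Let $K$ have a horizontal face whose edges have angle $\vartheta$ modulo $\pi/3$. Then $J^k(K)$ is the $k$th unit vector $\mathbf e_k$ if $\vartheta=\vartheta_+$, and it is $0$ if $\vartheta=\vartheta_-$.
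\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\mathbb C^3$ satisfy $\zeta\cdot\zeta=0$. For a unit equilateral triangle with unit normal $n$ and edge vectors $e_1,e_2,e_3$, define
\[
F_\zeta=(\zeta\cdot n)^5,\qquad G_\zeta=(\zeta\cdot n)\Bigl(\alpha(\zeta\cdot n)^6+\sum_{j=1}^3(\zeta\cdot e_j)^6\Bigr).
\]
We claim that, for a suitable constant $\alpha$, both functions sum to zero over the faces of every regular tetrahedron, taken with the outward normals $n_1,\dots,n_4$.

Each sum is a homogeneous polynomial in $\zeta$ that is invariant under the symmetries of the tetrahedron. It is therefore a polynomial in the elementary symmetric functions $s_2,s_3,s_4$ of the four numbers $\zeta\cdot n_i$, whose sum is zero. Here $s_2$ is a multiple of $\zeta\cdot\zeta$ and vanishes. Thus the sum of degree $5$ vanishes, and every sum of degree $7$ is a multiple of $s_3s_4$. Newton's identities give $\sum_i(\zeta\cdot n_i)^7=-7s_3s_4$, so a suitable $\alpha$ exists.

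Let $F$ be a linear combination of such functions, with values $F_i$ on the faces of a tetrahedron. Since $\sum F_i=0$, the vector $J=\frac34\sum F_in_i$ satisfies $J\cdot n_i=F_i$. The faces of an octahedron have the same normals, up to sign, and the same edge directions as the faces of a tetrahedron. As $F$ is odd in $n$, the vector $J$ of that tetrahedron has flux $F$ through all eight faces. The flux through a face depends only on that face, which proves the first property.

Now let $K$ have a horizontal face with angle $\vartheta$. Take $F_\zeta$ with $\zeta=(1,i,0)$. It vanishes on the horizontal face. The other three normals have horizontal parts $\frac{2\sqrt2}3e^{i\theta_j}$, where $\theta_j=\theta_0+2\pi j/3$ and $e^{6i\theta_0}=-e^{6i\vartheta}$. Since
\[
\sum_je^{5i\theta_j}(\cos\theta_j,\sin\theta_j)=\tfrac32e^{6i\theta_0}(1,-i),
\]
we get $J=c\,e^{6i\vartheta}(1,-i,0)$ with a constant $c\ne0$.

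Next take the sum of the $G_\zeta$ over $\zeta=(\cos\theta,\sin\theta,i)$ with $\theta=\vartheta_++2\pi j/3$, $j=0,1,2$. By threefold symmetry, $J$ is vertical. Its value is the flux through the horizontal face, namely
\[
3i\Bigl(-\alpha+\tfrac{15}{16}+\tfrac3{32}\cos6(\vartheta-\vartheta_+)\Bigr).
\]
Take real and imaginary parts of these two currents. The differences between their values at $\vartheta_+$ and at $\vartheta_-$ span $\R^3$. Linear combinations, minus constant vectors, have the second property.
\end{proof}

For a packing $X$, we define bounded vector fields $J^k_X$ on $\R^3$. Consider a cell of $X$ around which $X$ is $s_0$-close to a Barlow packing on a ball of radius $R$. On this cell we use the value of $J^k$ at a nearest regular cell. Elsewhere we use $0$. By (E4) and the first property in Lemma~\ref{lem:current}, the distribution $\dv J_X^k$ is a measure, and for some constant $\rho'$,
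\begin{equation}\label{eq:div}
|\dv J^k_X|(B(z,1))\le CE_X(B(z,\rho')).
\end{equation}

Let $u(z)=1$ if $X$ is $\delta_1$-close to $\Omega_+$ on $B(z,2R)$, and let $u(z)=0$ otherwise. The second property and Lemma~\ref{lem:match} give
\begin{equation}\label{eq:J}
|J^k_X(z)-u(z)\mathbf e_k|^2\le CV(X\cap B(z,\rho'))+CE_X(B(z,\rho'))+o(1).
\end{equation}

\begin{lemma}\label{lem:pure}
There is $c_0>0$, independent of $t$, such that for every cube $P$ of side $b\in[c_0\beta/10,c_0\beta]$,
\[
\min\bigl\{|P\cap\{u=0\}|,\,|P\cap\{u=1\}|\bigr\}\le C\cost(2P)+o(b^3).
\]
Here $2P$ is the concentric cube of side $2b$.
\end{lemma}

\begin{proof}
Let $a$ be the minimum. We may assume that it is attained by $\{u=1\}$, as we can replace $u$ by $1-u$ and $J^k_X$ by $\mathbf e_k-J^k_X$. Let $\psi$ be Bogovskii's solution of $\dv\psi=u-a/b^3$ on $P$, extended by zero. Then
\[
\frac a2\le\int u\dv\psi=\sum_k\int(u\mathbf e_k-J^k_X)\cdot\nabla\psi_k-\sum_k\int\psi_k\,d(\dv J^k_X).
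\]
By~\eqref{eq:J} and $\|\nabla\psi\|_2\le C\sqrt a$, the first sum is at most $C\sqrt a\,(\cost(2P)+o(b^3))^{1/2}$.

By~\eqref{eq:div}, the second sum has absolute value at most $C\sum_AE_X(A)\sup|\psi|$. Here $A$ runs over the tiles, and the supremum is over a bounded neighborhood of $A$. Since $\|\psi\|_\infty\le Cb\le C\beta$, the hot tiles contribute at most $C\cost(2P)$. By Morrey's inequality and the bound on $\|\nabla\psi\|_4$, the function $\psi$ oscillates by $o(b)$ over distances $O(\sqrt\beta)$. So the other tiles contribute at most
\[
\frac{CK_*}\beta\bigl(\|\psi\|_1+o(b^4)\bigr)\le Cc_0\,a+o(b^3).
\]
For small $c_0$, the term $Cc_0a$ can be absorbed into the left-hand side.
\end{proof}

\subsection{Good blocks}
A block $\B$ is \emph{sound} if $\cost(\B)<\tau|\B|$. By Proposition~\ref{prop:upper},
\begin{equation}\label{eq:sound}
I_\B[\omega(X;\B)]\le e^{(f+C\eps)|\B|},\qquad I_\B[\omega(X;\B)\mathbf 1\{\B\text{ unsound}\}]\le e^{(f+C\eps-\tau)|\B|}.
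\end{equation}
Two blocks are \emph{adjacent} if they share at least a corner. A block is \emph{good} if it and its $26$ neighbors are sound. Otherwise it is \emph{bad}.

\begin{proposition}\label{prop:type}
Every good block $\B$ has a unique \emph{type} $\sigma\in\{+,-\}$ such that $X$ is $\delta$-close to $\Omega_\sigma$ on $B(z,8R)$ for all $z\in2\B$ outside a set of volume $Ct^{3/2}\ell^3$. Adjacent good blocks have the same type.
\end{proposition}

\begin{proof}
Cover $2\B$ by a grid of cubes of side $b=c_0\beta/3$. Label each cube by the majority value of $u$. By Lemma~\ref{lem:pure}, $u$ agrees with the labels outside a set of volume $C\tau\ell^3$.

Suppose two cubes share a face and have different labels. Lemma~\ref{lem:pure}, for a cube of side $3b$ that contains both, shows that there is cost at least $cb^3$ nearby. So these faces have total area at most $C\tau\ell^3/b\le Ct\ell^2$. By the isoperimetric inequality in a box, one label covers all but a volume $Ct^{3/2}\ell^3$.

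By Lemma~\ref{lem:match}, $X$ is $\delta$-close to one of the templates on $B(z,8R)$, except for $z$ in a set of volume $C\tau\delta^{-2}\ell^3=Ct^2\ell^3$. The value $u(z)$ tells which template it is. This proves the first claim. The second follows because the doubles of adjacent blocks overlap in a volume of at least $|\B|$.
\end{proof}

A good block of type $\sigma$ is called \emph{$\sigma$-good}.

\section{Gluing samples of one phase}\label{sec:glue}
Let $\T$ be the torus of $N\times N\times N$ blocks. All bounds below are uniform in $N$. Lemma~\ref{lem:trial}, applied to all sites of the torus with $D=0$, gives
\begin{equation}\label{eq:Zlower}
\log Z\ge(f-C\eps)|\T| .
\end{equation}

For a union of blocks $S$, let $\partial S$ be the set of its blocks that are adjacent to a block outside $S$. Call $Y\subset S$ \emph{$\sigma$-clamped} if $\hat Y=Y\cup(\Omega_\sigma\setminus S)$ is a packing that is $\eps/(10\beta)$-close to $\Omega_\sigma$ on $(\T\setminus S)^{+2R}$. Set
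\[
Z_\sigma(S)=\int_{\sigma\text{-clamped}}\omega(\hat Y;S)\,dY .
\]
Suppose the sets $S_i$ partition $\T$. A union of $\sigma$-clamped configurations in them is a packing, since the gaps of the template are at least $\eps/\beta$. Within distance $R$ of the interfaces, its energy density is $O(1/\beta)$ by (E3). Therefore
\begin{equation}\label{eq:super}
\log Z\ge\sum_i\bigl(\log Z_\sigma(S_i)-O(\ell^2)\,\#\partial S_i\bigr).
\end{equation}

\begin{proposition}\label{prop:glue}
Let $q(X)$ be the number of blocks in $\partial S$ that are not $\sigma$-good. Then
\[
I_S\bigl[\omega(X;S)\,e^{-C\beta\ell^2q(X)}\bigr]\le Z_\sigma(S)\exp\bigl(Ct^{25/2}\ell^3\,\#\partial S\bigr).
\]
\end{proposition}

\begin{proof}
The case $\partial S=\emptyset$ is trivial. Otherwise, we cut off a shell of $S$ and refill it using Lemma~\ref{lem:trial}.

\textbf{The cut.} For $j\in[\ell/8,\ell/4]$, let $S_j$ be the set of points at $\ell^\infty$-distance more than $j$ from $\T\setminus S$, measured along the block axes. The shell $S\setminus S_j$ lies in the blocks of $\partial S$ and can be partitioned into tiles.

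Along each block axis, the sites of $\Omega_\sigma$ have at most $C$ different coordinates per unit length. So each unit interval contains a value $j$ for which all faces of $S_j$ are more than $2\delta$ away from all sites. Let $\mathcal J$ contain one such value for each integer unit interval in $[\ell/8,\ell/4]$.

Let $C_1$ be a large constant and put $W=2C_1\delta\beta/\eps=2C_1t^3\ell$. The \emph{tube} is the set of points within $\ell^\infty$-distance $2W$ of an edge of $S_j$. The \emph{damaged set} $\mathcal D$ is the union of
\begin{itemize}
\item the surface of the tube,
\item the part of the surface of $S_j$ inside the tube, and
\item the points $z$ on the surface of $S_j$ for which $X$ is not $\delta$-close to $\Omega_\sigma$ on $B(z,3R)$.
\end{itemize}
The first two parts have area at most $CW\ell\,\#\partial S$. Each point is within $5R$ of only boundedly many of the surfaces with $j\in\mathcal J$. By Proposition~\ref{prop:type} and averaging, for every $X$ there is thus $j\in\mathcal J$ with
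\begin{equation}\label{eq:damage}
|\mathcal D^{+5R}|\le C\bigl(t^{3/2}\#\partial S+q(X)\bigr)\ell^2 .
\end{equation}

\textbf{The filling.} Let $\Sigma$ be the set of sites of $\Omega_\sigma$ in the shell that are more than $3$ away from $\mathcal D$. Outside the tube, a site $x$ at distance $d(x)\le W$ from $S_j$ is near a single face of $S_j$. Let $\nu$ be the outward normal of that face, and put
\[
D(x)=\Bigl(C_1\delta-\frac{\eps\,d(x)}{2\beta}\Bigr)\nu .
\]
At all other sites, put $D=0$. No bond of $\Sigma$ crosses the surface of the tube, so Lemma~\ref{lem:trial}, or its mirror image, applies. For $w\in\mathcal W$, let
\[
Y=(X\cap S_j)\cup\{x+D(x)+w(x)/\beta:x\in\Sigma\}.
\]

We check that $Y$ is a packing. Suppose that a site $x\in\Sigma$ is within $1.2$ of a particle of $X\cap S_j$. The surface of $S_j$ between them is not damaged. So the particle is within $\delta$ of a site $y\in S_j$, and $xy$ is a bond that crosses the face. The nonzero components of bonds along the block axes are bounded away from zero, so $(x-y)\cdot\nu\ge c$. The two particles are therefore at distance at least $1+cC_1\delta-\delta-o(1)$. This exceeds $1$ for large $C_1$. The new particles stay in the shell, and $D=0$ near $\T\setminus S$. Hence $Y$ is $\sigma$-clamped.

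\textbf{The weight.} In $S_j$, at distance more than $R$ from its surface, the energies of $\hat Y$ and $X$ agree. On $\mathcal D^{+4R}$ we use the bound in (E2). Around each remaining point within $2R$ of the surface of $S_j$, the packing $\hat Y$ is $C\delta$-close to $\Omega_\sigma$. The energy density there is at most $C\delta$ by (E3). On the rest of the shell, (E3) also applies. In total,
\[
\beta E_{\hat Y}(S)\le\beta E_X(S_j)+\beta\sum_Ke(K)+C\beta|\mathcal D^{+5R}|+C\beta\delta\ell^2\#\partial S ,
\]
where the sum is the one in Lemma~\ref{lem:trial}. The potential of the new particles is at most $(C\delta^2W\ell^2+o(\ell^3))\#\partial S$. By~\eqref{eq:param},
\[
\beta t^{3/2}\ell^2=t^{25/2}\ell^3,\qquad\beta\delta\ell^2=t^{16}\ell^3,\qquad\delta^2W\ell^2=2C_1t^{13}\ell^3,\qquad\eps\ell^3=t^{13}\ell^3 .
\]

For $Y'\subset S_j$, let $F_j(Y')$ be the integral of $\omega(\hat Y;S)$ over the $\sigma$-clamped $Y$ with $Y\cap S_j=Y'$. Thus $\int F_j=Z_\sigma(S)$. Lemma~\ref{lem:trial} and~\eqref{eq:damage} now give
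\[
\omega(X;S_j)\,e^{-C\beta\ell^2q(X)}\le F_j(X\cap S_j)\exp\bigl(-f|S\setminus S_j|+Ct^{25/2}\ell^3\#\partial S\bigr).
\]
Multiply by $\omega(X;S\setminus S_j)$, sum over the at most $\ell$ values of $j$, and apply $I_S$. By Proposition~\ref{prop:upper}, the shell contributes at most $e^{(f+C\eps)|S\setminus S_j|}$. This proves the claim.
\end{proof}

\section{Phase coexistence}\label{sec:coex}
Let $X$ have the Gibbs distribution on $\T$. It is invariant under $\Theta$ and under block translations.

\subsection{Large contours are rare}
A \emph{contour} is a connected component of the bad blocks. Its \emph{extent} is the least $k$ such that it lies in a cube of $k\times k\times k$ blocks. Let $p_n$ be the probability that a given block belongs to a contour of extent at least $n$.

Fix $n\le\sqrt N$. Call a contour \emph{large} if its extent is at least $n$, and let $\Gamma$ be the union of the large contours. The \emph{hull} of a small contour consists of the contour and the blocks that it encloses. A block is \emph{exposed} if it lies neither in $\Gamma$ nor in a hull. Exposed blocks are good. A block outside $\Gamma$ that is adjacent to $\Gamma$ is exposed, since a hull cannot contain a large contour.

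All exposed blocks in one component of $\T\setminus\Gamma$ have the same type. To see this, join two of them by a path in the component. The outer boundary of a small contour is connected~\cite{Tim} and consists of good blocks. We can therefore reroute the path around each small contour in turn, until it uses only good blocks. Proposition~\ref{prop:type} then applies along the path.

Give each component this type, with type $+$ if it has no exposed block. Let $A_\sigma$ be the union of the components of type $\sigma$.

\begin{lemma}\label{lem:peierls}
Put $\kappa=\tau\ell^3/100$. For large $N$ and all $n\le\sqrt N$,
\[
p_n\le N^{-3}+2(Ce^{-\kappa})^n .
\]
\end{lemma}

\begin{proof}
We use induction on $n$. Let $\pi$ be the probability that a given block lies in the hull of a small contour. Let $\theta_\sigma$ be the probability that it lies in $A_\sigma$, so that $\theta_++\theta_-+p_n=1$. If $n=1$, then $\pi=0$. If $n>1$, the induction hypothesis gives, for large $N$,
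\begin{equation}\label{eq:pi}
\pi\le\sum_{k<n}(2k+1)^3p_k\le e^{-\kappa/2}.
\end{equation}
In that case, symmetry gives $\theta_\sigma\ge(1-p_1-\pi)/2\ge1/4$.

\textbf{Splitting the free energy.} Let the label $\xi$ record $\Gamma$, the unsound blocks in $\Gamma$, and the sets $A_\pm$. For a union of blocks $S$, define
\[
\Phi_\xi(S)=\Ex[\log\omega(X;S)\mid\xi]+\mathsf h(X\cap S\mid\xi),
\]
where the entropy is that of the conditional law. Let $\mathsf H(\xi)$ be the Shannon entropy of the label. Since $\log Z=\Ex\log\omega(X;\T)+\mathsf h(X)$, subadditivity gives
\begin{equation}\label{eq:split}
\log Z\le\mathsf H(\xi)+\Ex\Phi_\xi(A_+)+\Ex\Phi_\xi(A_-)+\Ex\Phi_\xi(\Gamma).
\end{equation}
At least one in $27$ blocks of $\Gamma$ is unsound. By~\eqref{eq:var} and~\eqref{eq:sound},
\begin{equation}\label{eq:Gamma}
\Ex\Phi_\xi(\Gamma)\le(f+C\eps-\tau/27)\,p_n|\T| .
\end{equation}

\textbf{Recombination.} We claim that
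\begin{equation}\label{eq:leaves}
\Ex\Phi_\xi(A_\sigma)\le\theta_\sigma\log Z+Ct^{25/2}p_n|\T| .
\end{equation}
Write $\theta=\theta_\sigma$, and assume $\theta>0$. Take independent copies $X^1,X^2,\dots$ of $X$, with labels $\xi^i$ and sets $A^i=A^i_\sigma$. The sets $S_i=A^i\setminus\bigcup_{k<i}A^k$ almost surely partition $\T$. Given $X^i$, each block of $A^i$ belongs to $S_i$ with probability exactly $(1-\theta)^{i-1}$. Shearer's inequality~\eqref{eq:shearer} therefore yields
\begin{equation}\label{eq:sum}
\Ex\sum_i\Phi_{\xi^i}(S_i)\ge\sum_i(1-\theta)^{i-1}\,\Ex\Phi_\xi(A_\sigma)=\frac1\theta\,\Ex\Phi_\xi(A_\sigma).
\end{equation}

Let $\B,\B'$ be adjacent blocks. If $A_\sigma$ contains exactly one of them, then the other is in $\Gamma$. This has probability at most $2p_n$. The two blocks lie in different sets $S_i$ only if the first $A^i$ that contains one of them contains exactly one. Hence $\Ex\sum_i\#\partial S_i\le Cp_nN^3/\theta$.

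Let $q_i$ count the blocks of $\partial S_i$ that are not $\sigma$-good for $X^i$. Suppose that $\B$ is such a block, with a neighbor $\B'\notin S_i$. Then $\B$ is not exposed for $X^i$. So it lies in a hull, and $\B'\in A^i$. Thus some $A^k$ with $k<i$ contains $\B'$ but not $\B$, and no other earlier set contains $\B$. By independence,
\[
\Ex\sum_iq_i\le CN^3p_n\pi\sum_i(i-1)(1-\theta)^{i-2}=CN^3p_n\pi/\theta^2 .
\]

Condition on all labels. By~\eqref{eq:var}, Proposition~\ref{prop:glue} and~\eqref{eq:super},
\[
\sum_i\Phi_{\xi^i}(S_i)\le\log Z+Ct^{25/2}\ell^3\sum_i\#\partial S_i+C\beta\ell^2\sum_i\Ex[q_i\mid\text{labels}].
\]
Take expectations, use~\eqref{eq:sum} and multiply by $\theta$. Since $\pi/\theta\le4e^{-\kappa/2}$, we obtain~\eqref{eq:leaves}.

\textbf{The entropy of the label.} Insert~\eqref{eq:Gamma} and~\eqref{eq:leaves} into~\eqref{eq:split}, and use~\eqref{eq:Zlower} for the remaining term $p_n\log Z$. The result is
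\[
\mathsf H(\xi)\ge\bigl(\tau/27-Ct^{25/2}\bigr)p_n|\T|\ge2\kappa\,p_nN^3
\]
for small $t$.

On the other hand, at most $C^k$ connected sets of $k$ blocks contain a given block. A large contour has at least $n$ blocks. Given $\Gamma$, there are at most $2C^{\#\Gamma}$ labels, where $\#\Gamma$ counts blocks. So Jensen's inequality gives
\[
\mathsf H(\xi)\le\kappa\,\Ex\#\Gamma+\log\sum_\xi e^{-\kappa\#\Gamma}\le\kappa\,p_nN^3+\log2+2N^3(Ce^{-\kappa})^n .
\]
Comparing the two bounds completes the induction.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n=\lfloor\sqrt N\rfloor$. By Lemma~\ref{lem:peierls},
\[
\Pr[\Gamma\ne\emptyset]\le p_nN^3/n\to0\qquad(N\to\infty).
\]
Let $s_\B=\pm1$ if $\B$ is $\pm$-good, and $s_\B=0$ if it is bad. When $\Gamma=\emptyset$, all exposed blocks have the same type. By~\eqref{eq:pi}, for large $N$ and all blocks $\B,\B'$,
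\begin{equation}\label{eq:lro}
\Ex[s_\B s_{\B'}]\ge1-6e^{-\kappa/2}.
\end{equation}

The local densities of the torus distributions are bounded uniformly in $N$. So a subsequence converges on all bounded local measurable functions. The limit $\mu$ is a Gibbs measure. It is invariant under $\Theta$ and block translations, and it satisfies~\eqref{eq:lro}.

By the ergodic theorem, the spatial average $\bar s$ of the $s_\B$ exists almost surely. It is tail-measurable and changes sign under $\Theta$. Moreover $|\bar s|\le1$ and $\Ex\bar s^2\ge1-6e^{-\kappa/2}$. Conditioning on a tail event preserves the Gibbs property. Hence
\[
\mu_\pm=\mu(\,\cdot\mid\pm\bar s>0)
\]
are distinct periodic Gibbs measures, exchanged by $\Theta$. Under $\mu_\pm$, a block is $\pm$-good with probability $1-o(1)$. By Proposition~\ref{prop:type}, the expected fraction of centers farther than $\delta$ from $\Omega_\pm$ is at most $Ct^{3/2}$. This proves the first part for small $t$.

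For the second part, put
\[
V_1(x)=\sum_{y\in\Omega_+}\varphi(x-y)-\sum_{y\in\Omega_-}\varphi(x-y).
\]
By~\eqref{eq:lro}, symmetry and Proposition~\ref{prop:type}, each of the events $V_1(X)\ge|\T|$ and $V_1(X)\le-|\T|$ has probability at least $1/3$ on large tori. Replacing $V$ by $V-hV_1$ therefore multiplies the partition function by at least $e^{|h||\T|}/3$. The pressure $\mathsf p(h)$ is the limit of the logarithm of the partition function per unit volume. It thus satisfies $\mathsf p(h)\ge\mathsf p(0)+|h|$ and is not differentiable at $0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AW} B. Alder and T. Wainwright. Phase transition for a hard sphere system. \emph{J. Chem. Phys.} 27 (1957).
\bibitem{BFMH} P. Bolhuis, D. Frenkel, S.-C. Mau and D. Huse. Entropy difference between crystal phases. \emph{Nature} 388 (1997).
\bibitem{BLRW} L. Bowen, R. Lyons, C. Radin and P. Winkler. Fluid-solid transition in a hard-core system. \emph{Phys. Rev. Lett.} 96 (2006).
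\bibitem{BMP} L. Bowen, M. Michelen and W. Perkins. A phase transition for the hard sphere model on the hyperbolic plane. arXiv:2607.23873.
\bibitem{CAC} A. Chowdhury, B. Ackerson and N. Clark. Laser-induced freezing. \emph{Phys. Rev. Lett.} 55 (1985).
\bibitem{CGFS} F. Chung, R. Graham, P. Frankl and J. Shearer. Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A} 43 (1986).
\bibitem{DGS} P. Delsarte, J.-M. Goethals and J. Seidel. Spherical codes and designs. \emph{Geom. Dedicata} 6 (1977).
\bibitem{DR} D. Dereudre and C. Renaud-Chan. First-order phase transition for Gibbs point processes with saturated interactions. arXiv:2602.11078.
\bibitem{DKMO} A. DeSimone, R. Kohn, S. M\"uller and F. Otto. A compactness result in the gradient theory of phase transitions. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 131 (2001).
\bibitem{FH} S. Ferguson and T. Hales. A formulation of the Kepler conjecture. \emph{Discrete Comput. Geom.} 36 (2006). Numbering as in arXiv:math/9811072.
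\bibitem{FGKP} T. Friedrich, A. G\"obel, M. Krejca and M. Pappik. A spectral independence view on hard spheres via block dynamics. arXiv preprint, 2021.
\bibitem{Gaal} A. Ga\'al. Long-range order in a hard disk model in statistical mechanics. \emph{Electron. Commun. Probab.} 19 (2014).
\bibitem{Gal} G. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition, Springer, 2011.
\bibitem{GJMPPS} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller. Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps. arXiv:2606.28009.
\bibitem{HP} D. Hadas and R. Peled. On the critical fugacity of the hard-core model on regular bipartite graphs. arXiv:2603.27144.
\bibitem{Hal05} T. Hales. A proof of the Kepler conjecture. \emph{Ann. of Math.} 162 (2005).
\bibitem{Hal12} T. Hales. \emph{Dense Sphere Packings: A Blueprint for Formal Proofs}. Cambridge University Press, 2012.
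\bibitem{HS} W. Holsztynski and J. Slawny. Peierls condition and number of ground states. \emph{Comm. Math. Phys.} 61 (1978).
\bibitem{JK} W. Jin and R. Kohn. Singular perturbation and the energy of folds. \emph{J. Nonlinear Sci.} 10 (2000).
\bibitem{Kahn} J. Kahn. An entropy approach to the hard-core model on bipartite graphs. \emph{Combin. Probab. Comput.} 10 (2001).
\bibitem{Lag} J. Lagarias. Bounds for local density of sphere packings and the Kepler conjecture. \emph{Discrete Comput. Geom.} 27 (2002).
\bibitem{LMP} J. Lebowitz, A. Mazel and E. Presutti. Liquid-vapor phase transitions for systems with finite-range interactions. \emph{J. Stat. Phys.} 94 (1999).
\bibitem{Mat} G. Matheron. Mod\`ele s\'equentiel de partition al\'eatoire. Technical report, Fontainebleau, 1968.
\bibitem{MSS} A. Mazel, I. Stuhl and Y. Suhov. Kepler's conjecture and phase transitions in the high-density hard-core model on $\mathbb Z^3$. arXiv preprint, 2021.
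\bibitem{MP} M. Michelen and W. Perkins. Analyticity for classical gasses via recursion. \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{OAI} OpenAI. A radial continuum phase transition with algebraic decay. Preprint, github.com/openai/math, 2026.
\bibitem{Rue} D. Ruelle. Existence of a phase transition in a continuous classical system. \emph{Phys. Rev. Lett.} 27 (1971).
\bibitem{Tem} R. Temam. \emph{Mathematical Problems in Plasticity}. Gauthier-Villars, 1985.
\bibitem{Tim} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{Zah} M. Zahradn\'ik. An alternate version of Pirogov--Sinai theory. \emph{Comm. Math. Phys.} 93 (1984).
\end{thebibliography}
\end{document}
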